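\documentclass[12pt,fleqn]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{Note}[theorem]{Notation}
\numberwithin{equation}{section}
\def\a{\mathfrak{a}}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\E{{\bf E}}
\def\P{{\bf P}}
\def\ii{{\rm i}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\tr{\operatorname{tr}}
\def\Sine{\operatorname{Sine}}
\allowdisplaybreaks

\begin{document}

\begin{center}
{\large Rank-free estimates for the $W$-invariant Dunkl kernel of type $A$\\
and bulk universality at arbitrary coupling}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
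We estimate the logarithmic derivatives of the $W$-invariant Dunkl kernel of type $A_{N-1}$, with constants depending neither on the rank nor on the multiplicity $k>0$. We then prove that, as $N\to\infty$, the ensembles built from this kernel converge to the $\Sine_{2k}$ process at every point of the bulk. This covers the Dunkl heat kernel and its bridges with arbitrary bounded end points, the external source model with a general potential and an arbitrary bounded source, and the two-matrix model with general polynomial potentials at any coupling. We also obtain bulk universality for confined several-matrix models without any smallness condition on the interaction.
\end{abstract}

\section{Introduction and notations}\label{intro}

The Dunkl kernel of type $A$ is a basic object both in harmonic analysis and in random matrix theory. Its symmetrization gives the transition density of Dyson's Brownian motion and, for $k=1/2$ and $k=1$, it is the Harish-Chandra--Itzykson--Zuber integral. Graczyk and Sawyer \cite{GS} found its size in every fixed rank. Here we let the rank grow and determine the local structure of the measures that it defines.

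Let $W=S_N$ act on $\R^N$, let $\sigma_{ij}$ denote the transpositions and fix $k>0$. We use the chamber $\a^+=\{x_1<\dots<x_N\}$ and the weight $\omega_k(X)=\prod_{i<j}|x_i-x_j|^{2k}$. The Dunkl operators are
\begin{align*}
T_i=\partial_i+k\sum_{j\ne i}\frac{1-\sigma_{ij}}{x_i-x_j}.
\end{align*}
The Dunkl kernel is the analytic solution of $T_iE_k(\cdot,\lambda)=\lambda_iE_k(\cdot,\lambda)$, $1\le i\le N$, with $E_k(0,\lambda)=1$. It is symmetric in its two arguments, and $E_k(tX,\lambda)=E_k(X,t\lambda)$, $E_k(wX,w\lambda)=E_k(X,\lambda)$. For real $\lambda$, the function $E_k(\cdot,\lambda)$ is the Laplace transform of a compactly supported probability measure \cite{R2}. The spherical function is
\begin{align*}
\psi_\lambda(X)=\frac1{N!}\sum_{w\in W}E_k(X,w\lambda).
\end{align*}
The closure of $\Delta_k=\sum_iT_i^2$, defined on $C_c^\infty$, generates a self-adjoint semigroup on $L^2(\omega_k)$ with kernel (see \cite{R1})
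\begin{align}\label{heat}
p_t(X,Y)=c_t\,e^{-(|X|^2+|Y|^2)/(4t)}\,E_k(X,Y/(2t)).
\end{align}
Replacing $E_k$ by $\psi$ gives the $W$-invariant heat kernel $p^W_t$.

The main theorem of \cite{GS} states that
\begin{align}\label{GS}
\psi_\lambda(X)\asymp\frac{e^{\langle\lambda,X\rangle}}{\prod_{i<j}(1+(x_j-x_i)(\lambda_j-\lambda_i))^k},\qquad X,\lambda\in\overline{\a^+}.
\end{align}
Other estimates in fixed rank can be found in \cite{AT,DH,Langen}. Consider now a random point $X\in\a^+$ with density proportional to
\begin{align}\label{model}
\omega_k(X)\,e^{-N\sum_iV(x_i)}\prod_{\nu=1}^m\psi_{N\lambda^\nu}(X).
\end{align}
When $X$ and the $\lambda^\nu$ have bounded entries, the factors in the denominator of \eqref{GS} are close to $1$ for most neighbouring indices. This suggests that nearby particles interact through $\omega_k$ alone, as the universality hypothesis of Wigner, Dyson and Mehta predicts. The estimate \eqref{GS} cannot prove it: the quotient of its two sides is $1$ at $X=0$ and tends to $\prod_{j\le N}\Gamma(jk)/\Gamma(k)$ in regular directions, so its constants are exponential in $N^2\log N$.

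To state the results, put
\begin{align*}
\mu_N=\frac1N\sum_i\delta_{x_i},\qquad \Xi_N^a=\sum_i\delta_{N(x_i-a)},\quad a\in\R.
\end{align*}
Point configurations carry the vague topology. For $m=0$ and $V(x)=x^2$, Valk\'o and Vir\'ag \cite[Theorem 1]{VV} proved that $\Xi_N^0$ converges in law to the $\Sine_\beta$ process with $\beta=2k$, suitably dilated. We write $\Sine_{2k}(r)$ for the law of its dilate of intensity $r$. For $r=0$ this is the empty configuration, and for random $r$ we mean the mixture. For $k=1$ it is the determinantal process with kernel $\sin(\pi r(\xi-\xi'))/(\pi(\xi-\xi'))$. A sequence of random variables $Z_N$ has {\it bounded moments} if $\sup_N\E|Z_N|^q<\infty$ for all $q>0$.

\begin{theorem}\label{main}
Let $k>0$ and $m\ge0$. Let $V\in C^2(\R)$ satisfy $V(x)\ge cx^2-C$ for some $c>0$, with $V''$ of at most polynomial growth. For each $N$, let $\lambda^1,\dots,\lambda^m\in\R^N$ be possibly random vectors whose norms $\|\lambda^\nu\|_\infty$ have bounded moments. Assume that, given these vectors, $X$ has the density \eqref{model}.

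Then the sequence $(\mu_N)$ is tight. Along any subsequence where $\mu_N\to\mu$ in law, the following holds. Almost surely, the distribution function of $\mu$ is differentiable everywhere, with a bounded derivative $\rho$. For every $a\in\R$ such that $\rho(a)>0$ almost surely, $\Xi_N^a$ converges in law to $\Sine_{2k}(\rho(a))$.
\end{theorem}

There is no averaging in $a$. Nothing is assumed on the arrangement of the entries of the $\lambda^\nu$, on the convexity of $V$ or on the support of $\mu$. Most of the proof applies to a larger class.

\begin{definition}\label{adm}
For each $N$, let $U\in C^2(\R^N)$ be a possibly random function and let $X\in\a^+$ have, given $U$, a density proportional to $e^U\omega_k$. Put $f_i=N^{-1}\partial_iU(X)$. The sequence is {\it admissible} if there are random variables $\Lambda=\Lambda_N\ge1$ with bounded moments such that
\begin{align*}
|x_i|,|f_i|\le\Lambda,\qquad f_j-f_i\ge-\Lambda(x_j-x_i)\ \ (i<j),\qquad \nabla^2U(X)\ge-N\Lambda\,I.
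\end{align*}
\end{definition}

\begin{theorem}\label{general}
Consider an admissible sequence.
\begin{enumerate}
\item[(i)] For any real numbers $a_N$, the sequence $(\Xi_N^{a_N})$ is tight and each of its limit laws is $\Sine_{2k}(r)$ for some random $r\ge0$.
\item[(ii)] If $\Phi$ is bounded, continuous and homogeneous of degree $0$ on $(0,\infty)^n$, then
\begin{align*}
\E\,\frac1N\sum_{i=1}^{N-n}\Phi(x_{i+1}-x_i,\dots,x_{i+n}-x_{i+n-1})
\end{align*}
converges to the Palm mean of $\Phi$ on $n$ consecutive gaps of $\Sine_{2k}(1)$.
\item[(iii)] If $\mu_N\to\mu$ in law along a subsequence, then $\mu$ has almost surely a bounded density $\rho$. Along this subsequence, the L\'evy--Prokhorov distance from the law of $\Xi^a_N$ to $\Sine_{2k}(\rho(a))$ tends to $0$ in $L^1_{\rm loc}(da)$.
\end{enumerate}
\end{theorem}

\begin{remark}
By \eqref{count} below, convergence in law of $\Xi_N^a$ implies the vague convergence of all its correlation functions. We give no rate of convergence and do not treat the edges of the spectrum. Nor do we address the uniqueness of the limit $\mu$; statement (ii) does not depend on it.
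\end{remark}

For $m=0$, bulk universality is known for all $k$ under regularity assumptions on $V$ \cite{BEY,Sh}. For Dyson's Brownian motion it is known for $k\ge1/2$, even at short times \cite{LSY}. For its bridges, the case $k=1$ with smooth boundary data is treated in \cite{AH}. For non-quadratic potentials and $m=1$, Riemann--Hilbert methods apply when $k=1$ and the data are special, such as a source with two values \cite{BDK}, an equispaced source \cite{CW}, or a two-matrix model with an even quartic potential \cite{DK,DKM}. The closest general result is due to Figalli and Guionnet \cite{FG}, who treat several real symmetric or Hermitian matrices with a sufficiently weak interaction. At arbitrary coupling, the general results known to us are macroscopic \cite{G,GM,GZ}.

Several ideas in the proof come from elsewhere. Loop equations were used to control small scales in \cite{BMP}. Lemma \ref{stationary} is a Mermin--Wagner argument, see \cite{FP}. Descriptions of $\Sine_\beta$ in infinite volume were given in \cite{DHLM,EHL}, the second one by optimal transport, and Bourgade and Huang have announced a characterization by loop equations. Proposition \ref{unique} adapts Liggett's coupling argument \cite{Liggett} and uses the monotonicity of gaps exploited by Tsai \cite{Tsai}. Proposition \ref{monotone} uses the method of invariant convex sets \cite{Ouhabaz}.

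Section \ref{kernel} contains the rank-free estimates of $\psi_\lambda$. The two theorems are proved in Section \ref{proofs}. In Section \ref{app} they are applied to the heat kernel and to matrix models.

\section{Rank-free estimates of the spherical functions}\label{kernel}

We begin with a monotonicity property of the non-invariant kernel.

\begin{proposition}\label{monotone}
Let $X\in\a^+$, $\lambda\in\R^N$ and let $h$ be continuous and nondecreasing on $\R$. Then $\sum_{w\in W}h((w\lambda)_i)\,E_k(X,w\lambda)$ is nondecreasing in $i$.
\end{proposition}

\begin{proof}
Let $\mathcal H$ be the space of fields $\Phi\in L^2(\omega_k;\R^N)$ with $\Phi(wX)=w\Phi(X)$. The heat semigroup acts on $\mathcal H$ componentwise. The smooth compactly supported fields form a core for its quadratic form, and on them
\begin{align*}
\mathcal E(\Phi)=\int\big(|D\Phi|^2+2k\,J_X(\Phi(X))\big)\,\omega_k\,dX,\qquad J_X(u)=\sum_{i<j}\frac{(u_i-u_j)^2}{(x_i-x_j)^2}.
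\end{align*}
By mollification, the formula extends to compactly supported Lipschitz fields.

Let $\Pi$ be the Euclidean projection onto the cone $\overline{\a^+}$ and let $\alpha_i={\bf e}_{i+1}-{\bf e}_i$. If $v=\Pi u$, then $u=v-\sum_ic_i\alpha_i$, where $c_i\ge0$ and $c_i=0$ unless $v_i=v_{i+1}$. When $v_i=v_{i+1}$ and $X\in\a^+$,
\begin{align*}
\partial_{\alpha_i}J_X(v)=2\sum_{l\ne i,i+1}(v_i-v_l)\left(\frac1{(x_{i+1}-x_l)^2}-\frac1{(x_i-x_l)^2}\right)\le0,
\end{align*}
because each term is nonpositive. Since $J_X$ is convex, $J_X(v)\le J_X(u)$. Moreover, if $v_{i+1}>v_i$, then $u_{i+1}-u_i=v_{i+1}-v_i+c_{i-1}+c_{i+1}>0$, with $c_0=c_N=0$. Thus $u_i=u_{i+1}$ implies $v_i=v_{i+1}$.

Let $\mathcal K\subset\mathcal H$ be the closed cone of fields mapping $\a^+$ into $\overline{\a^+}$. The projection of $\Phi$ onto $\mathcal K$ is the equivariant extension of $\Pi\circ\Phi|_{\a^+}$. For $\Phi$ in the core, this extension is continuous across the walls by the last remark, hence Lipschitz. As $\Pi$ is a contraction, the projection does not increase $\mathcal E$ on the core. By lower semicontinuity, the same holds on the whole form domain. So, for $\Phi_0\in\mathcal K$, the unique minimizer $(1-t\Delta_k)^{-1}\Phi_0$ of $\|\Phi-\Phi_0\|^2+t\,\mathcal E(\Phi)$ lies in $\mathcal K$. Hence the semigroup preserves $\mathcal K$.

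We apply this at time $1/2$ to $\Phi(Y)=\theta(Y)\,(h(y_1),\dots,h(y_N))$, where $\theta\ge0$ is symmetric, continuous and compactly supported. By \eqref{heat},
\begin{align*}
\int h(y_i)\,E_k(X,Y)\,e^{-|Y|^2/2}\,\theta(Y)\,\omega_k(Y)\,dY
\end{align*}
is nondecreasing in $i$. It remains to let $\theta$ concentrate on the orbit $W\lambda$.
\end{proof}

\begin{theorem}\label{rankfree}
Let $\|\lambda\|_\infty\le B$. The function $u=\log\psi_\lambda$ is convex. For $X\in\a^+$, put
\begin{align*}
u_i=\partial_iu(X),\qquad s_i=\partial_i^2u(X)+k\sum_{j\ne i}\frac{u_j-u_i}{x_j-x_i}.
\end{align*}
Then, for all $N$ and $k>0$,
\begin{align*}
-B\le u_1\le\dots\le u_N\le B,\qquad 0\le s_i\le B^2,\qquad |s_j-s_i|\le4B\,|u_j-u_i|.
\end{align*}
\end{theorem}

\begin{proof}
Convexity holds because $\psi_\lambda$ is the Laplace transform of a positive measure. Choose $w\in W$ with probability proportional to $E_k(X,w\lambda)$ and put $\zeta=w\lambda$. Since $\psi_\lambda$ is symmetric and $(\partial_i\psi_\lambda)\circ\sigma_{ij}=\partial_j\psi_\lambda$, we have
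\begin{align*}
\E\,\zeta_i=\frac{T_i\psi_\lambda}{\psi_\lambda}=u_i,\qquad \E\,\zeta_i^2=\frac{T_i^2\psi_\lambda}{\psi_\lambda}=u_i^2+s_i.
\end{align*}
So $u_i$ and $s_i$ are the mean and the variance of a variable with values in $[-B,B]$. The functions $t$ and $2Bt\pm t^2$ are nondecreasing on this interval. By Proposition \ref{monotone}, for $i<j$ we have $u_i\le u_j$ and $|\E\,\zeta_j^2-\E\,\zeta_i^2|\le2B(u_j-u_i)$. Finally, $|u_j^2-u_i^2|\le2B(u_j-u_i)$.
\end{proof}

\begin{lemma}\label{norm}
Let $V\ge cx^2-C$ be continuous, let $X$ have the density \eqref{model} with fixed $\lambda^\nu$, and put $B=\sum_\nu\|\lambda^\nu\|_\infty$. There is $C_0=C_0(k,V,c)$ such that
\begin{align*}
\P(\|X\|_\infty>C_0+4B/c+t)\le e^{-t},\qquad t\ge0.
\end{align*}
The ensembles of Theorem \ref{main} are admissible.
\end{lemma}

\begin{proof}
Label the particles at random. By Theorem \ref{rankfree}, the logarithm of the product over $\nu$ in \eqref{model} is $NB$-Lipschitz in each variable. Also,
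\begin{align*}
|x-x_j|\le(1+|x|)(1+|x_j|),\qquad\int_0^1\log|x-x_j|\,dx\ge\log(1+|x_j|)-C.
\end{align*}
We bound the normalization from below by Jensen's inequality on $[0,1]$. The density of one particle, given the others, is then at most
\begin{align*}
\exp\big(N\,[\,C+2k\log(1+|x|)+B(1+|x|)-V(x)\,]\big).
\end{align*}
For a suitable $C_0\ge1$, this is at most $e^{-N|x|}$ when $|x|\ge C_0+4B/c$. A union bound gives the first claim. By Theorem \ref{rankfree}, the second one holds with
\begin{align*}
\Lambda=1+B+\|X\|_\infty+\sup_{|x|\le\|X\|_\infty}(|V'(x)|+|V''(x)|).
\end{align*}
\end{proof}

\section{Proof of the universality}\label{proofs}

Throughout this section we consider an admissible sequence.

\begin{Note}
The constants $C$ may depend on $k$, on the moment bounds of $\Lambda$ and on fixed test functions, but not on $N$, $a$ or $z$. We write $\varphi[x,y]=(\varphi(y)-\varphi(x))/(y-x)$ and $\varphi[x,x]=\varphi'(x)$. We put $\xi_i=N(x_i-a)$ and $g_i=\xi_{i+1}-\xi_i$. We fix smooth functions $\chi_0$ and $\chi$ such that ${\bf 1}_{[-1,1]}\le\chi_0\le{\bf 1}_{[-2,2]}$, and $\chi\ge0$ is supported in $[-1,1]$ with integral $1$. For $z=a+\ii\eta$, $\eta>0$, let
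\begin{align*}
G_N(z)=\frac1N\sum_i\frac1{x_i-z},\qquad e_N(z)=k\,G_N(z)^2-\frac1N\sum_i\frac{f_i}{x_i-z}.
\end{align*}
\end{Note}

Since $f_i+\Lambda x_i$ is nondecreasing in $i$, we have
\begin{align}\label{TV}
\sum_i|f_{i+1}-f_i|\le6\Lambda^2.
\end{align}

\subsection{Integration by parts}

For a $C^1$ vector field $v$ on $\overline{\a^+}$, which may depend on $U$, put
\begin{align*}
\delta v=\frac{\operatorname{div}(e^U\omega_k\,v)}{e^U\omega_k}=\sum_i\partial_iv_i+2k\sum_{i<j}\frac{v_j-v_i}{x_j-x_i}+N\sum_if_iv_i.
\end{align*}

\begin{lemma}\label{ibp}
If $v$ is real and both $|v|$ and the negative part of $\delta v$ are integrable, then $\E\,\delta v=0$. If $v_i=\varphi(x_i)$, where $\varphi$ is smooth, complex valued, bounded and Lipschitz, then
\begin{align}\label{second}
\E|\delta v|^2\le\E\Big[(1+k)\sum_{i,j}|\varphi[x_i,x_j]|^2+N\Lambda\sum_i|\varphi(x_i)|^2\Big].
\end{align}
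\end{lemma}

\begin{proof}
The weight $\omega_k$ vanishes on the walls and its gradient is locally integrable. So the divergence theorem applies to $\theta(|X|/R)\,v$, where $\theta$ is a decreasing cutoff. Letting $R\to\infty$ gives the first claim. For the second one we may take $\varphi$ real. With $H=-\log(e^U\omega_k)$, direct differentiation gives
\begin{align*}
\delta\big((\delta v)\,v-(v\cdot\nabla)v\big)&=(\delta v)^2-\sum_i\varphi'(x_i)^2-\nabla^2H(v,v),\\
\nabla^2H(v,v)&=2k\sum_{i<j}\varphi[x_i,x_j]^2-\nabla^2U(v,v).
\end{align*}
We apply the first claim to the field on the left and use $\nabla^2U\ge-N\Lambda I$.
\end{proof}

\begin{lemma}\label{loop}
For $1/N\le\eta\le1$ and $q\ge1$, we have
\begin{align*}
\|\Im G_N(z)\|_{L^q}\le C_q,\qquad\|e_N(z)\|_{L^2}\le C/(N\eta).
\end{align*}
\end{lemma}

\begin{proof}
Write $G=G_N(z)$, $r_i=1/(x_i-z)$ and $y=\Im G=\eta N^{-1}\sum_i|r_i|^2$. Since $\Im(r_i\bar r_j)=\eta\,|r_ir_j|^2(x_j-x_i)$,
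\begin{align*}
\Im(\bar G\,e_N)=k\,|G|^2y+\frac\eta{N^2}\sum_{i<j}|r_ir_j|^2(f_j-f_i)(x_j-x_i).
\end{align*}
Now $\sum_{i<j}|r_ir_j|^2(x_j-x_i)^2\le\sum_i|r_i|^2\sum_j|r_j|^2(x_j-a)^2\le N\sum_i|r_i|^2$. Therefore
\begin{align}\label{pointwise}
y\,(k|G|^2-\Lambda)\le\Im(\bar G\,e_N).
\end{align}
For the field $r=(r_i)$ we have
\begin{align}\label{deltar}
\delta r=-N^2e_N+(k-1)\sum_ir_i^2,\qquad N^{-2}\sum_i|r_i|^2=\frac y{N\eta}.
\end{align}
Moreover, $|r\cdot\nabla\bar G|$ and $|r\cdot\nabla y|$ are at most $N^{-1}\sum_i|r_i|^3\le N^2y$. Lemma \ref{ibp}, applied to the imaginary part of $y^q\bar G\,r$, and \eqref{pointwise} now give
\begin{align*}
\E\big[y^{q+1}(k|G|^2-\Lambda)\big]\le C_q\,\E\big[(y^{q+1}+y^q)\,|G|\big].
\end{align*}
By Young's inequality and $|G|\ge y$, we get $\E\,y^{q+3}\le C_q\,\E[\Lambda y^{q+1}+y^{q-1}]$. The first bound follows by H\"older's inequality. Next, \eqref{second} yields
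\begin{align*}
\E|\delta r|^2\le\E\big[(1+k)N^2y^2/\eta^2+N^2\Lambda y/\eta\big]\le CN^2/\eta^2,
\end{align*}
and \eqref{deltar} gives the second bound.
\end{proof}

As $\Im G_N(a+\ii/N)=\sum_i(1+\xi_i^2)^{-1}$ and $a$ is arbitrary, it follows that
\begin{align}\label{count}
\Big\|\sum_i\varphi(\xi_i)\Big\|_{L^q}\le C_q\sum_{p\in\Z}\,\sup_{[p,p+1]}|\varphi|.
\end{align}
In particular the processes $\Xi_N^a$ form a tight family.

\begin{lemma}\label{repulsion}
The sum of $1/(\xi_j-\xi_i)$ over the pairs $i<j$ with $\xi_i,\xi_j\in[-1,1]$ has expectation at most $C$.
\end{lemma}

\begin{proof}
Call this sum $S$ and let $n=\Xi_N^a([-3,3])$. Put
\begin{align*}
t_i=\sum_j\operatorname{sgn}(i-j)\,\chi_0(\xi_j),\qquad v_i=N^{-1}\chi_0(\xi_i)\,t_i.
\end{align*}
Then $|t_i|\le n$, $\sum_iv_i=0$, and $t_j-t_i\ge\chi_0(\xi_i)+\chi_0(\xi_j)$ for $i<j$. The first and last sums in $\delta v$ are $O(\Lambda n^2)$. For a pair $i<j$ of points in $[-3,3]$,
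\begin{align*}
\frac{v_j-v_i}{x_j-x_i}\ge\chi_0(\xi_j)\,\frac{t_j-t_i}{\xi_j-\xi_i}-Cn.
\end{align*}
A point $\xi_l\notin[-3,3]$ contributes
\begin{align*}
\sum_i\frac{Nv_i}{\xi_i-\xi_l}=\sum_iNv_i\left(\frac1{\xi_i-\xi_l}+\frac1{\xi_l}\right)=O(n^2/\xi_l^2).
\end{align*}
Thus $\delta v\ge4kS-Cn^2(\Lambda+\sum_l(1+\xi_l^2)^{-1})$. We conclude by Lemma \ref{ibp} and \eqref{count}.
\end{proof}

\subsection{The local limits}

Let $\Xi$ be the limit in law of $\Xi_N^{a_N}$ along a subsequence. It satisfies \eqref{count} and the bound of Lemma \ref{repulsion}, so it has no multiple points.

\begin{lemma}\label{stationary}
The law of $\Xi$ is invariant under translations.
\end{lemma}

\begin{proof}
Let $\theta_n(\xi)=n^{-1}\sum_{p=n+1}^{2n}\chi_0(2^{-p}\xi)$ and $v_i=N^{-1}\theta_n(\xi_i)$. For $|\xi|\le|\xi'|$, the divided difference of $\chi_0(2^{-p}\,\cdot)$ at $\xi$, $\xi'$ is $O(1/|\xi'|)$. It vanishes unless $|\xi|\le2^{p+1}$ and $|\xi'|\ge2^p$. Hence
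\begin{align*}
\sum_{i,j}\theta_n[\xi_i,\xi_j]^2\le\frac C{n^2}\sum_{n<p\le p'\le2n}\#\{i:|\xi_i|\le2^{p+1}\}\sum_{|\xi_j|\ge2^{p'}}\xi_j^{-2}.
\end{align*}
By \eqref{count}, the term indexed by $(p,p')$ has expectation $O(2^{p-p'})$. So \eqref{second} gives $\E(\delta v)^2\le C/n+C\,4^n/N$.

Let $\varphi\in C_c^\infty(\R)$ be real and $F_s=\exp(\ii\sum_j\varphi(\xi_j+s))$, with $s$ in a bounded interval. As $\theta_n=1$ on $[-2^n,2^n]$, for large $n$ we have
\begin{align*}
\partial_s\,\E F_s=\E[v\cdot\nabla F_s]=-\E[F_s\,\delta v].
\end{align*}
We integrate in $s$, let $N\to\infty$ and then $n\to\infty$.
\end{proof}

We use the ergodic theorem and the Palm theory of stationary point processes \cite[Chapters 10 and 11]{Kallenberg}. The intensity $\iota=\lim_{L\to\infty}\Xi([0,L])/L$ exists almost surely, and $\Xi$ is empty on $\{\iota=0\}$. For continuous $\varphi=O((1+\xi^2)^{-1})$, the mean ergodic theorem and \eqref{count} give
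\begin{align}\label{ergodic}
\frac1L\int\varphi(\xi/L)\,\Xi(d\xi)\longrightarrow\iota\int\varphi\qquad\text{in mean square.}
\end{align}
Given $\iota=r>0$, the process is still stationary and its law is determined by its Palm law $\P_r$. Under $\P_r$ the gaps $(g_i)_{i\in\Z}$ form a stationary sequence whose averages tend to $1/r$.

For a sequence of positive numbers, write $g_{i,l}=g_i+\dots+g_l$ and
\begin{align}\label{b}
b_i=2k\left[\frac2{g_i}-\sum_{l>i}\left(\frac1{g_{i+1,l}}-\frac1{g_{i,l}}\right)-\sum_{l<i}\left(\frac1{g_{l,i-1}}-\frac1{g_{l,i}}\right)\right].
\end{align}
If the sequence is stationary and $\E[1/g_0]<\infty$, both series converge in $L^1$, since their terms are positive and their expectations telescope.

\begin{definition}
A stationary sequence of positive random variables is an {\it equilibrium sequence} if $\E[1/g_0]<\infty$, if $g_{1,n}/n\to1$ almost surely, and if
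\begin{align}\label{equil}
\E\,\mathcal AF=0,\qquad\text{where}\quad\mathcal AF=(2\partial_0-\partial_1-\partial_{-1})F+b_0F,
\end{align}
for all $n\ge1$ and all $F(g_{-n},\dots,g_n)$ in $C_c^1((0,\infty)^{2n+1})$.
\end{definition}

For such a sequence $\E\,g_0=1$. Moreover, \eqref{equil} extends to bounded $C^1$ functions with bounded gradient. Indeed, a cutoff at $g_j=\varepsilon$ has derivative at most $Cg_j^{-1}{\bf 1}_{g_j\le2\varepsilon}$, which tends to $0$ in $L^1$.

\begin{proposition}\label{limit}
For almost every value $r>0$ of $\iota$, the sequence $(rg_i)$ is an equilibrium sequence under $\P_r$.
\end{proposition}

\begin{proof}
The integrability of $1/g_0$ follows from Lemma \ref{repulsion}. As \eqref{equil} is invariant under dilations, it suffices to prove it for $(g_i)$. Fix $F$ as in the definition and $h\in C_c^\infty(0,\infty)$. Let $\tau$ be the shift of indices. For finite $N$, put $\bar\xi_i=(\xi_i+\xi_{i+1})/2$ and
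\begin{align*}
\Theta=h\Big(\frac1L\sum_j\chi(\xi_j/L-3)\Big),\qquad
v=\frac\Theta N\sum_i\chi(\bar\xi_i/L)\,F(\tau^ig)\,({\bf e}_{i+1}-{\bf e}_i),
\end{align*}
omitting the terms which involve undefined gaps. For large $L$, the direction ${\bf e}_{i+1}-{\bf e}_i$ changes neither $\bar\xi_i$ nor $\Theta$ on the support of the $i$-th term. Consequently
\begin{align*}
\delta v=\Theta\sum_i\chi(\bar\xi_i/L)\,\big[\mathcal AF(\tau^ig)+F(\tau^ig)(f_{i+1}-f_i)\big],
\end{align*}
where the series \eqref{b} are now finite. By Lemma \ref{ibp} and \eqref{TV},
\begin{align}\label{approx}
\Big|\E\Big[\Theta\cdot\frac1L\sum_i\chi(\bar\xi_i/L)\,\mathcal AF(\tau^ig)\Big]\Big|\le\frac CL.
\end{align}

On the support of $F(\tau^ig)$, the term of $b_i$ due to a point $\xi_l$ is at most $C(1+(\xi_l-\xi_i)^2)^{-1}$. By \eqref{count}, the factor multiplying $\Theta$ is bounded in mean square, uniformly in $N$ and $L$, and the tails of the series are uniformly small. Without these tails, the expression is continuous at every simple configuration. So \eqref{approx} holds for $\Xi$.

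By \eqref{ergodic}, we may replace $\Theta$ by $h(\iota)$ as $L\to\infty$. By Campbell's formula, the resulting expectation does not depend on $L$ and equals
\begin{align*}
\int h(r)\,r\,\E_r[\mathcal AF]\,\P(\iota\in dr).
\end{align*}
It therefore vanishes. As $h$ is arbitrary and a countable family of functions $F$ suffices, the result follows.
\end{proof}

\subsection{Uniqueness of the equilibrium sequence}

\begin{proposition}\label{unique}
Any two equilibrium sequences $g$ and $g'$ have the same law.
\end{proposition}

\begin{proof}
Write $b_i'$ for \eqref{b} evaluated at $g'$, and $d_i=g_i-g_i'$. We first construct a jointly stationary triple $(g,g',\sigma)$ such that
\begin{align}\label{triple}
|\sigma_i|\le1,\qquad\sigma_id_i=|d_i|,\qquad\E[\sigma_0(b_0-b_0')]\ge0.
\end{align}

Fix $K$ and let $\gamma=(g_1,\dots,g_K)$, $b=(b_1,\dots,b_K)$, and similarly $\gamma'$, $b'$. Let $A$ be the Cartan matrix of type $A_K$. By stationarity, \eqref{equil} gives
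\begin{align}\label{score}
\E[A\nabla F(\gamma)+F(\gamma)\,b]=0
\end{align}
for bounded $F\in C^1(\R^K)$ with bounded gradient. Since $A$ is invertible, the partial derivatives of the law of $\gamma$ are finite measures. This law is therefore absolutely continuous, and so is the law of $\gamma'$.

Let $c(u)=\sum_{i\le K}(u_i^2+K^{-2})^{1/2}$. By Kantorovich duality \cite[Theorem 5.10]{Villani}, there are a coupling of $\gamma$, $\gamma'$ and functions $\phi$, $\tilde\phi$ on $\R^K$ such that
\begin{align*}
\phi(u)+\tilde\phi(u')\le c(u-u')
\end{align*}
everywhere, with equality almost surely at $(\gamma,\gamma')$. These functions can be taken to be $c$-transforms of each other, so they are Lipschitz. By absolute continuity they are almost surely differentiable at $\gamma$ and $\gamma'$, and then
\begin{align*}
\nabla\phi(\gamma)=-\nabla\tilde\phi(\gamma')=\nabla c(\gamma-\gamma')=:(\sigma_1,\dots,\sigma_K).
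\end{align*}
We extend the coupling to the whole sequences by means of their conditional laws.

Let $\phi_t$, $\tilde\phi_t$ be the convolutions of $\phi$, $\tilde\phi$ with the centred Gaussian law of covariance $2tA$. Put $\Psi(t)=\E[\phi_t(\gamma)+\tilde\phi_t(\gamma')]$. A common translation of $u$ and $u'$ does not change $c(u-u')$, so $\Psi(t)\le\Psi(0)$. On the other hand, \eqref{score} applied to the functions $\partial_i\phi_t$ and $\partial_i\tilde\phi_t$ gives
\begin{align*}
\frac{d\Psi}{dt}=-\E[b\cdot\nabla\phi_t(\gamma)+b'\cdot\nabla\tilde\phi_t(\gamma')],\qquad t>0.
\end{align*}
As $t\to0$, the gradients converge boundedly and almost everywhere. Hence
\begin{align*}
\sum_{i=1}^K\E[\sigma_i(b_i-b_i')]\ge0.
\end{align*}
Also $|\sigma_i|\le1$ and $0\le|d_i|-\sigma_id_i\le1/K$ for $1\le i\le K$.

Put $\sigma_i=0$ for the other indices, shift the triple by a uniform index in $\{1,\dots,K\}$, and take a limit in law as $K\to\infty$. The limit is stationary. The laws of $g$ and $g'$ remain fixed, and $b_0$ can be approximated in $L^1$ by bounded continuous functions. So \eqref{triple} holds.

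We now show that \eqref{triple} forces $g$ and $g'$ to be ordered. Put
\begin{align*}
R_i=\sum_{l=i}^{i+n}\frac1{g_{i,l}}-\sum_{l=i+1}^{i+n}\frac1{g_{i+1,l}},
\end{align*}
and let $L_i$ be its mirror image, in which the indices run to the left. Then $2k(R_i+L_i)\to b_i$ in $L^1$ as $n\to\infty$. With $w_{i,l}=1/(g_{i,l}\,g'_{i,l})$, we have $R_i-R_i'=\sum_{j=i}^{i+n}M_{ij}d_j$, where
\begin{align*}
M_{ii}=-\sum_{l=i}^{i+n}w_{i,l},\qquad M_{ij}=\sum_{l=j}^{i+n}(w_{i+1,l}-w_{i,l})>0\quad(i<j\le i+n).
\end{align*}
Each $M_{ij}d_j$ is integrable, being at most $(n+1)(1/g_j+1/g_j')$ in absolute value. Telescoping in $i$, we find
\begin{align*}
\sum_{i=-n}^{-1}M_{i0}=\sum_{l=0}^{n-1}(w_{0,l}-w_{l-n,l})\le-M_{00}.
\end{align*}
Therefore, by stationarity,
\begin{align*}
\E[\sigma_0(R_0-R_0')]=\E\sum_{i=-n}^0\sigma_iM_{i0}d_0\le-\E\sum_{i=-n}^{-1}(w_{i+1,0}-w_{i,0})\,(|d_0|-\sigma_id_0).
\end{align*}
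In the same way $\E[\sigma_0(L_0-L_0')]\le0$. Letting $n\to\infty$ and comparing with \eqref{triple}, we obtain $\sigma_id_0=|d_0|$ for all $i<0$, and so $d_id_0\ge0$. By stationarity, all nonzero $d_i$ have the same sign. Thus
\begin{align*}
\frac1n\sum_{i=1}^n|d_i|=\frac{|g_{1,n}-g'_{1,n}|}n\longrightarrow0,
\end{align*}
and the ergodic theorem gives $\E|d_0|=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general} (i) and (ii)]
The ensemble with $U=-N\sum_ix_i^2$ is admissible by Lemma \ref{norm}, and for it $e_N(z)=kG_N(z)^2+2zG_N(z)+2$. We take $z=\ii L/N$ in Lemma \ref{loop}, and let $N\to\infty$ and then $L\to\infty$. By \eqref{ergodic}, the limit of $\Xi_N^0$ has the constant intensity $\iota=\pi^{-1}\sqrt{2/k}$. By \cite{VV} and Proposition \ref{limit}, the Palm gaps of $\Sine_{2k}(1)$ form an equilibrium sequence.

For a general limit $\Xi$, Propositions \ref{limit} and \ref{unique} now show that $\P_r$ is the Palm law of $\Sine_{2k}(r)$. So $\Xi$ has the law $\Sine_{2k}(\iota)$, which is (i).

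Let $\bar\Phi$ be the Palm mean in (ii) and consider
\begin{align*}
\Psi(\Xi)=\sum_i\chi(\xi_i)\,\big(\Phi(g_i,\dots,g_{i+n-1})-\bar\Phi\big),
\end{align*}
again omitting undefined terms. For every $r\ge0$, this functional is almost surely continuous and has mean zero under $\Sine_{2k}(r)$. By (i) and \eqref{count}, $\E\,\Psi(\Xi_N^a)\to0$ boundedly in $a$. Now $\int\Psi(\Xi_N^a)\,da=N^{-1}\sum_i(\Phi(g_i,\dots,g_{i+n-1})-\bar\Phi)$, and the set $|a|>R+1$ contributes at most $C\,\P(\Lambda>R)$ to the expectation. This proves (ii).
\end{proof}

\subsection{Identification of the intensity}

The passage from the scale $1/N$ to a scale $\eta$ is controlled by
\begin{align*}
\mathcal D_N(a,\eta)=\inf_{c\in\R}\ \frac1N\sum_j\frac{|f_j-c|}{|x_j-a-\ii/N|}\cdot\frac\eta{|x_j-a-\ii\eta|}.
\end{align*}

\begin{lemma}\label{criterion}
Let $\eta_N\to0$ and $N\eta_N\to\infty$. Suppose that $\mathcal D_N(a,\eta_N)\to0$ in probability and that $\pi^{-1}\Im G_N(a+\ii\eta_N)\to r$ in law. Then $\Xi_N^a$ converges in law to $\Sine_{2k}(r)$.
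\end{lemma}

\begin{proof}
For real $c$ we have
\begin{align}\label{square}
k\left(G_N(z)-\frac c{2k}\right)^2=\frac{c^2}{4k}+\frac1N\sum_j\frac{f_j-c}{x_j-z}+e_N(z).
\end{align}
In the upper half-plane, $|\Im u-\Im u'|^2\le|u-u'|\,|u+u'|$. Subtracting \eqref{square} at $z=a+\ii L/N$ and at $z'=a+\ii\eta_N$, where $1\le L\le N\eta_N$, we get
\begin{align*}
k\,\Big|\sum_j\frac L{\xi_j^2+L^2}-\Im G_N(z')\Big|^2\le\mathcal D_N(a,\eta_N)+|e_N(z)|+|e_N(z')|.
\end{align*}
Take any joint limit $(\Xi,r)$ and then let $L\to\infty$. Lemma \ref{loop} and \eqref{ergodic} give $\iota=r$, and we know that $\Xi$ has the law $\Sine_{2k}(\iota)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general} (iii)]
We may freely pass to further subsequences. By Skorokhod's representation, assume that $(\mu_N,\Lambda_N)\to(\mu,\Lambda_\infty)$ almost surely, and let $G$ be the Stieltjes transform of $\mu$. By \eqref{pointwise} and Lemma \ref{loop}, $k|G(z)|^2\le\Lambda_\infty$ for $0<\eta\le1$. So $\mu$ has a bounded density $\rho$.

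Choose $\eta_N\to0$ so slowly that $N\eta_N\to\infty$ and $\sup_a|(G_N-G)(a+\ii\eta_N)|\to0$ in probability. By Fatou's theorem,
\begin{align}\label{fatou}
\pi^{-1}\Im G_N(a+\ii\eta_N)\longrightarrow\rho(a)\quad\text{in probability}
\end{align}
whenever the distribution function of $\mu$ is almost surely differentiable at $a$. This is the case for almost every $a$.

Let $f_N$ be the piecewise linear function with values $f_i$ at the points $x_i$, constant on the two unbounded intervals. Taking $c=f_N(a)$ and using Fubini's theorem,
\begin{align*}
\int\mathcal D_N(a,\eta)\,da\le\int|f_N'(t)|\int_0^\infty\frac{\eta\,\mu_N([t-u,t+u])}{|u-\ii/N|\,|u-\ii\eta|}\,du\,dt.
\end{align*}
Let $Y_N^2=N^{-1}\sum_{p\in\Z}\Xi_N^0([p,p+1))^2$. These variables are tight by \eqref{count} and $|x_i|\le\Lambda_N$. By the Cauchy--Schwarz inequality, $\mu_N([t-u,t+u])\le CY_N(u+1/N)^{1/2}$. With \eqref{TV}, we obtain
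\begin{align*}
\int\mathcal D_N(a,\eta_N)\,da\le C\Lambda_N^2\,Y_N\sqrt{\eta_N}\longrightarrow0\quad\text{in probability.}
\end{align*}
Along a subsequence, $\mathcal D_N(a,\eta_N)\to0$ in probability for almost every $a$. Lemma \ref{criterion} and dominated convergence finish the proof.
\end{proof}

To treat a prescribed point $a$, we need the bound on $|s_j-s_i|$ of Theorem \ref{rankfree}.

\begin{proof}[Proof of Theorem \ref{main}]
The sequence is admissible by Lemma \ref{norm}, so $(\mu_N)$ is tight. We keep the notation of the preceding proof. Apply Theorem \ref{rankfree} to $N\lambda^\nu$, and let $\phi^\nu_N$ and $s^\nu_N$ interpolate, in the same way as $f_N$, the values $u_i/N$ and $s_i/N^2$. Then $f_i=\sum_\nu\phi_N^\nu(x_i)-V'(x_i)$. We drop $\nu$ when it is fixed. The function $\phi_N$ is nondecreasing and bounded by $\Lambda_N$, the functions $4\Lambda_N\phi_N\pm s_N$ are nondecreasing, and
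\begin{align}\label{dini}
\frac kN\sum_{j\ne i}\phi_N[x_i,x_j]\le s_N(x_i)\le\Lambda_N^2.
\end{align}

By Helly's theorem and Skorokhod's representation, we may also assume that $\phi_N\to\phi$ and $s_N\to s$ in $L^1_{\rm loc}$ almost surely, with $4\Lambda_\infty\phi\pm s$ nondecreasing. If $\phi$ is continuous at $x$, then so is $s$, and $x^N\to x$ implies $\phi_N(x^N)\to\phi(x)$ and $s_N(x^N)\to s(x)$. As $\m u$ has no atoms, Lemma \ref{loop} gives
\begin{align}\label{limloop}
k\,G(z)^2=\int\frac{f(y)}{y-z}\,\mu(dy),\qquad f=\sum_\nu\phi^\nu-V'.
\end{align}
Put $D(x)=\int\phi[x,y]\,\mu(dy)$.

\medskip\noindent{\it Step 1: almost surely, $s=kD$ holds $\mu$-almost everywhere.}
Let $x\in\operatorname{supp}\mu$ be a continuity point of $\phi$, and choose particles $x_i\to x$. In \eqref{dini}, discard the terms with $|x_j-x|\le h$, let $N\to\infty$ and then $h\to0$. This gives $s(x)\ge kD(x)$.

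For the field $v=N^{-1}\nabla\log\psi_{N\lambda^\nu}$, we have
\begin{align*}
N^{-2}\,\delta v=\frac1N\sum_i\big(s_N(x_i)+\phi_N(x_i)f_i\big).
\end{align*}
This is bounded by $2\Lambda_N^2$ and has mean zero, so $\E\int(s+\phi f)\,d\mu=0$. The imaginary part of the boundary value of \eqref{limloop} shows that $f(x)=2k\ {\rm p.v.}\!\int\mu(dy)/(y-x)$ for $\mu$-almost every $x$. The truncated Hilbert transforms of $\rho$ converge in $L^2$, and symmetrization gives $\int\phi f\,d\mu=-k\int D\,d\mu$. Hence $\E\int(s-kD)\,d\mu=0$, which proves the claim.

\medskip\noindent{\it Step 2: differentiability.}
From now on we fix a realization. Let $a\in\operatorname{supp}\mu$ and let $x_i$, $i=i_N$, be a particle nearest to $a$, so that $x_i\to a$. Let $c^\nu$ be a limit point of $\phi^\nu_N(x_i)$. It lies between the one-sided limits of $\phi^\nu$ at $a$. As in Step 1, \eqref{dini} gives
\begin{align}\label{dinilim}
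\int\frac{|\phi^\nu(y)-c^\nu|}{|y-a|}\,\mu(dy)<\infty.
\end{align}
With $c=\sum_\nu c^\nu-V'(a)$, equation \eqref{limloop} reads
\begin{align*}
k\left(G(z)-\frac c{2k}\right)^2=\frac{c^2}{4k}+\int\frac{f(y)-c}{y-z}\,\mu(dy).
\end{align*}
By dominated convergence, the right side has a nontangential limit at $a$. Hence so does the positive harmonic function $\Im G$. By the converse of Fatou's theorem \cite{Loomis}, the distribution function of $\mu$ is differentiable at $a$. Outside the support there is nothing to prove.

\medskip\noindent{\it Step 3: if $\rho(a)>0$, then $\phi$ is continuous at $a$ and $s(a)\le kD(a)$.}
Let $I_h=[a-h,a+h]$ and let $o_h$ be the supremum of $|\phi-c^\nu|$ on $I_{2h}$. Since $\rho(a)>0$, the integral of $\mu(dy)/|y-a|$ over each of the two intervals $2h<\pm(y-a)<\sqrt h$ is at least a constant times $\log(1/h)$ for small $h$. By monotonicity and \eqref{dinilim},
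\begin{align}\label{osc}
o_h\log(1/h)\longrightarrow0\qquad(h\to0).
\end{align}
In particular $\phi$ and $s$ are continuous at $a$, and $c^\nu=\phi(a)$. For $x\in I_h$,
\begin{align*}
D(x)\le\int_{\R\setminus I_{2h}}\frac{|\phi(y)-\phi(a)|+o_h}{|y-a|-h}\,\mu(dy)+\int_{I_{2h}}\phi[x,y]\,\mu(dy).
\end{align*}
The first integral tends to $D(a)$, by \eqref{dinilim}, \eqref{osc} and the boundedness of $\rho$. For the second one, Fubini's theorem gives $\iint_{I_{2h}^2}\phi[x,y]\,dx\,dy\le Ch\,o_h$. As $\mu(I_h)\sim2h\rho(a)$, its $\mu$-average over $x\in I_h$ tends to $0$. Averaging the identity of Step 1 over $I_h$ therefore gives $s(a)\le kD(a)$.

\medskip\noindent{\it Step 4: conclusion.}
Let $\rho(a)>0$ and let $i=i_N$ be as above. By \eqref{dini} and Step 3,
\begin{align*}
\limsup_{N\to\infty}\frac1N\sum_{j\ne i}\phi_N[x_i,x_j]\le D(a).
\end{align*}
The terms with $x_j\notin I_h$ contribute $\int_{\R\setminus I_h}\phi[a,y]\,\mu(dy)$ in the limit. It follows that
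\begin{align}\label{noatom}
\lim_{h\to0}\ \limsup_{N\to\infty}\ \frac1N\sum_{j\ne i,\ x_j\in I_h}\phi_N[x_i,x_j]=0.
\end{align}
Since $|x_j-x_i|\le2|x_j-a|$, the choice $c=f_i$ gives
\begin{align*}
\mathcal D_N(a,\eta_N)\le\frac2N\sum_{j\ne i}\Big(\Lambda_N+\sum_\nu\phi_N^\nu[x_i,x_j]\Big)\frac{\eta_N}{|x_j-a-\ii\eta_N|}.
\end{align*}
The terms with $x_j\notin I_h$ contribute $O(\eta_N/h)$ by \eqref{dini}. The others are controlled by \eqref{noatom} and by $\mu(I_h)\to0$. Thus $\mathcal D_N(a,\eta_N)\to0$ almost surely. The theorem follows from \eqref{fatou} and Lemma \ref{criterion}.
\end{proof}

\section{Applications}\label{app}

\subsection{The $W$-invariant Dunkl heat kernel and its bridges}

The diffusion in $\overline{\a^+}$ with transition density proportional to $p_t^W(Y,X)\,\omega_k(X)$ is Dyson's Brownian motion with parameter $\beta=2k$.

\begin{corollary}
Let $k,s,t>0$ and let $Y,Y'\in\R^N$ have entries bounded uniformly in $N$. The conclusions of Theorem \ref{main} hold for the densities proportional to
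\begin{align*}
p^W_{t/N}(Y,X)\,\omega_k(X)\qquad\text{and}\qquad p^W_{s/N}(Y,X)\,p^W_{t/N}(X,Y')\,\omega_k(X).
\end{align*}
\end{corollary}

\begin{proof}
By \eqref{heat}, the first density is \eqref{model} with $V(x)=x^2/(4t)$ and $\lambda^1=Y/(2t)$. For the second one, take $V(x)=(1/s+1/t)\,x^2/4$, $\lambda^1=Y/(2s)$ and $\lambda^2=Y'/(2t)$.
\end{proof}

For $k=1$, this gives the sine process in the bulk of non-intersecting Brownian bridges at a fixed intermediate time, with no regularity of the end points.

\subsection{The external source model and the two-matrix model}

For $k=1/2$ and $k=1$, the value $\psi_\lambda(X)$ is the Haar average of $e^{\tr(XO\lambda O^{-1})}$ over the orthogonal and the unitary group respectively, where $X$ and $\lambda$ are seen as diagonal matrices. Thus Theorem \ref{main} with $m=1$ applies to the eigenvalues of a real symmetric or Hermitian matrix $A$ with density proportional to $e^{-N\tr(V(A)-AB)}$, for any self-adjoint source $B$ of bounded norm. The next result covers the pair with density proportional to $e^{-N\tr(V_1(A)+V_2(B)-\tau AB)}$.

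\begin{theorem}
Let $k>0$ and $\tau\in\R$. Let $V_1$, $V_2$ be real polynomials of positive even degree with positive leading coefficients, not both quadratic. Let $(X,Y)\in\a^+\times\a^+$ have a density proportional to
\begin{align*}
\psi_{\tau NY}(X)\,e^{-N\sum_i(V_1(x_i)+V_2(y_i))}\,\omega_k(X)\,\omega_k(Y).
\end{align*}
Then the conclusions of Theorem \ref{main} hold for $X$ and for $Y$.
\end{theorem}

\begin{proof}
We can choose $c_1,c_2>0$ with $c_1c_2>32\,\tau^2$ and $V_j\ge c_jx^2-C$. In particular the density is integrable. As $\psi_{\tau NY}(X)=\psi_{\tau NX}(Y)$, Lemma \ref{norm} applies to each vector given the other. It yields
\begin{align*}
\|X\|_\infty\le C+\frac{4|\tau|}{c_1}\|Y\|_\infty+Z_1,\qquad\|Y\|_\infty\le C+\frac{4|\tau|}{c_2}\|X\|_\infty+Z_2,
\end{align*}
where $Z_j\ge0$ and $\P(Z_j>t)\le e^{-t}$. Both norms therefore have bounded moments. We apply Theorem \ref{main} with $\lambda^1=\tau Y$, and then with $X$ and $Y$ exchanged.
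\end{proof}

\subsection{Several matrices with a polynomial interaction}

\begin{theorem}
Let $d\ge2$ be an integer and $P=\sum_{\nu=1}^mA_\nu^{2d}+Q$, where $Q$ is any noncommutative polynomial of degree less than $2d$. Let $A_1,\dots,A_m$ be real symmetric $(k=1/2)$ or Hermitian $(k=1)$ matrices of size $N$, with joint density proportional to $e^{-N\Re\tr P}$. Then the eigenvalues of each $A_\nu$ form an admissible sequence, and so satisfy the conclusions of Theorem \ref{general}.
\end{theorem}

\begin{proof}
By H\"older's inequality, $\Re\tr P\ge\frac12\sum_\nu\tr A_\nu^{2d}-CN$. We first show that the operator norms have bounded moments. Start the Langevin equation
\begin{align*}
dA_\nu=-\nabla_{A_\nu}\Re\tr P\,dt+dZ_\nu
\end{align*}
from the given law. Here the $Z_\nu$ are independent standard matrix Brownian motions multiplied by $\sqrt{2/N}$. By Lemma \ref{norm} and Doob's inequality, $\zeta=1+\sup_{t\le1}\max_\nu\|Z_\nu\|$ has bounded moments. Put $Y_\nu=A_\nu-Z_\nu$ and $y=\max_\nu\|Y_\nu\|$. In operator norm,
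\begin{align*}
\dot Y_\nu=-2d\,Y_\nu^{2d-1}+O\big(\zeta\,(y+\zeta)^{2d-2}\big).
\end{align*}
Testing on an eigenvector which realizes $y$, we see that $\dot y\le-y^3$ almost everywhere on $\{y\ge C\zeta\}$. So there is no explosion, the given law is invariant, and $y(1)\le C\zeta$. The moment bound follows.

The density $e^{\mathcal U}$ of $A_1$ is smooth and invariant under conjugation. Its eigenvalues have a density proportional to $e^U\omega_k$, where $U$ is the restriction of $\mathcal U$ to diagonal matrices. With $S=\Re\tr P$ and derivatives taken in $A_1$,
\begin{align*}
\nabla\mathcal U&=-N\,\E[\nabla S\mid A_1],\\
\nabla^2\mathcal U(H,H)&=-N\,\E[\nabla^2S(H,H)\mid A_1]+N^2\operatorname{Var}(\partial_HS\mid A_1).
\end{align*}
The variable $\Lambda=C\,\E[(1+\max_\nu\|A_\nu\|)^{2d}\mid A_1]$ depends only on the eigenvalues of $A_1$ and has bounded moments. For large $C$, it satisfies
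\begin{align*}
\|A_1\|\le\Lambda,\qquad\|\nabla\mathcal U\|\le N\Lambda,\qquad\nabla^2\mathcal U(H,H)\ge-N\Lambda\tr H^2.
\end{align*}
We evaluate these bounds at the diagonal matrix $X$. Diagonal directions $H$ give $\nabla^2U\ge-N\Lambda I$. If $H$ has entries $1$ at $(i,j)$ and $(j,i)$ and $0$ elsewhere, second order perturbation of the eigenvalues gives $\nabla^2\mathcal U(H,H)=2N(f_j-f_i)/(x_j-x_i)$. This yields the remaining condition of Definition \ref{adm}. The other matrices are treated in the same way.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} A. Aggarwal and J. Huang, \textit{Local statistics and concentration for non-intersecting Brownian bridges with smooth boundary data}, preprint (2023).

\bibitem{AT} J.-Ph. Anker and B. Trojan, \textit{Optimal bounds for the Dunkl kernel in the dihedral case}, arXiv:2310.14830.

\bibitem{BDK} P. Bleher, S. Delvaux and A. Kuijlaars, \textit{Random matrix model with external source and a constrained vector equilibrium problem}, Comm. Pure Appl. Math. 64 (2011), 116--160.

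\bibitem{BEY} P. Bourgade, L. Erd\H os and H.-T. Yau, \textit{Universality of general $\beta$-ensembles}, Duke Math. J. 163 (2014), 1127--1190.

\bibitem{BMP} P. Bourgade, K. Mody and M. Pain, \textit{Optimal local law and central limit theorem for $\beta$-ensembles}, Comm. Math. Phys. 390 (2022), 1017--1079.

\bibitem{CW} T. Claeys and D. Wang, \textit{Random matrices with equispaced external source}, Comm. Math. Phys. 328 (2014), 1023--1077.

\bibitem{DHLM} D. Dereudre, A. Hardy, T. Lebl\'e and M. Ma\"{\i}da, \textit{DLR equations and rigidity for the Sine-beta process}, Comm. Pure Appl. Math. 74 (2021), 172--222.

\bibitem{DK} M. Duits and A. Kuijlaars, \textit{Universality in the two-matrix model: a Riemann--Hilbert steepest-descent analysis}, Comm. Pure Appl. Math. 62 (2009), 1076--1153.

\bibitem{DKM} M. Duits, A. Kuijlaars and M. Y. Mo, \textit{The Hermitian two matrix model with an even quartic potential}, Mem. Amer. Math. Soc. 217 (2012), no. 1022.

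\bibitem{DH} J. Dziuba\'nski and A. Hejna, \textit{Upper and lower bounds for Dunkl heat kernel}, arXiv:2111.03513.

\bibitem{EHL} M. Erbar, M. Huesmann and T. Lebl\'e, \textit{The one-dimensional log-gas free energy has a unique minimizer}, Comm. Pure Appl. Math. 74 (2021), 615--675.

\bibitem{FG} A. Figalli and A. Guionnet, \textit{Universality in several-matrix models via approximate transport maps}, Acta Math. 217 (2016), 81--176.

\bibitem{FP} J. Fr\"ohlich and C.-E. Pfister, \textit{On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems}, Comm. Math. Phys. 81 (1981), 277--298.

\bibitem{GS} P. Graczyk and P. Sawyer, \textit{Sharp estimates for $W$-invariant Dunkl and heat kernels in the $A_n$ case}, arXiv:2111.13529.

\bibitem{G} A. Guionnet, \textit{First order asymptotics of matrix integrals; a rigorous approach towards the understanding of matrix models}, Comm. Math. Phys. 244 (2004), 527--569.

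\bibitem{GM} A. Guionnet and \'E. Maurel-Segala, \textit{Matrix models at low temperature}, preprint (2022).

\bibitem{GZ} A. Guionnet and O. Zeitouni, \textit{Large deviations asymptotics for spherical integrals}, J. Funct. Anal. 188 (2002), 461--515.

\bibitem{Kallenberg} O. Kallenberg, \textit{Foundations of Modern Probability}, second edition, Springer, 2002.

\bibitem{LSY} B. Landon, P. Sosoe and H.-T. Yau, \textit{Fixed energy universality of Dyson Brownian motion}, Adv. Math. 346 (2019), 1137--1332.

\bibitem{Langen} L. Langen, \textit{Uniform bounds on the Dunkl kernel}, arXiv:2607.02176.

\bibitem{Liggett} T. M. Liggett, \textit{Coupling the simple exclusion process}, Ann. Probab. 4 (1976), 339--356.

\bibitem{Loomis} L. H. Loomis, \textit{The converse of the Fatou theorem for positive harmonic functions}, Trans. Amer. Math. Soc. 53 (1943), 239--250.

\bibitem{Ouhabaz} E. M. Ouhabaz, \textit{Invariance of closed convex sets and domination criteria for semigroups}, Potential Anal. 5 (1996), 611--625.

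\bibitem{R1} M. R\"osler, \textit{Generalized Hermite polynomials and the heat equation for Dunkl operators}, Comm. Math. Phys. 192 (1998), 519--542.

\bibitem{R2} M. R\"osler, \textit{Positivity of Dunkl's intertwining operator}, Duke Math. J. 98 (1999), 445--463.

\bibitem{Sh} M. Shcherbina, \textit{Change of variables as a method to study general $\beta$-models: bulk universality}, J. Math. Phys. 55 (2014), 043504.

\bibitem{Tsai} L.-C. Tsai, \textit{Infinite dimensional stochastic differential equations for Dyson's model}, Probab. Theory Related Fields 166 (2016), 801--850.

\bibitem{VV} B. Valk\'o and B. Vir\'ag, \textit{Continuum limits of random matrices and the Brownian carousel}, Invent. Math. 177 (2009), 463--508.

\bibitem{Villani} C. Villani, \textit{Optimal Transport, Old and New}, Springer, 2009.

\end{thebibliography}
\end{document}
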